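\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\En}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Infinite groups of finite exponent have almost exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every infinite finitely generated group of finite exponent has growth at least $\exp(t^\alpha)$ for all $\alpha<1$. In fact, the entropy of the random walk at time $t$ is at least $t^\alpha$. Nothing is assumed about the exponent or about the way the group is presented. It follows that Grigorchuk's Gap Conjecture holds for groups of finite exponent, and that every free Burnside group, including $B(2,5)$, is either finite or has growth $\exp(t^{1-o(1)})$.
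\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $X$, and let $\gamma_G^X(t)$ be the number of its elements of length at most $t$. The \emph{random walk} on $G$ is the product $w_t=x_1\cdots x_t$ of independent letters, each equal to $1$ with probability $1/2$ and otherwise uniformly distributed in $X^{\pm1}$. Its Shannon entropy $H_G^X(t)$ satisfies
$$H_G^X(t)\le\log\gamma_G^X(t).$$
The group has \emph{finite exponent} if it satisfies a law $g^n=1$, that is, if it is a quotient of a free Burnside group $B(m,n)$.

For $m\ge2$ and odd $n\ge665$, Adian showed that $B(m,n)$ has exponential growth \cite{Abook} and is non-amenable \cite{A}; the range $n\ge557$ was reached in \cite{CST}. Osin \cite{Osin} proved that for large odd $n$ both properties hold uniformly over all generating sets, and Atabekyan \cite{At} extended this to non-cyclic finitely generated subgroups. All these proofs depend on the small cancellation structure of a particular presentation. They do not apply to small exponents or to arbitrary quotients, and it is not clear from them whether the law itself is responsible for the fast growth. Periodicity alone is not, as Grigorchuk's groups of intermediate growth show \cite{Gri}. This leads to a well-known problem (see, for example, \cite{Sapir}).

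\medskip
{\bf Question.} {\it Can an infinite finitely generated group of finite exponent have intermediate growth? Can it be amenable?}
\medskip

We show that such a group must come very close to exponential growth.

\begin{thm}\label{main}
Let $G$ be an infinite group of finite exponent with a finite generating set $X$. Then for every $\alpha<1$ and all sufficiently large $t$,
$$H_G^X(t)\ge t^\alpha\qquad\text{and hence}\qquad\gamma_G^X(t)\ge\exp(t^\alpha).$$
\end{thm}

The Question itself remains open: our method does not reach $\alpha=1$ (see the Remark in Section 5), and it does not prove non-amenability.

By Gromov's theorem \cite{Gro}, an infinite periodic group has superpolynomial growth. As far as we know, the best published bound covering all groups of finite exponent is the general estimate $t^{(\log\log t)^c}$ of Shalom and Tao \cite{ST}. Grigorchuk's \emph{Gap Conjecture} \cite{Gap} predicts that a group growing more slowly than $\exp(\sqrt t)$ is virtually nilpotent. It is known for residually nilpotent groups, and with a smaller exponent for residually solvable groups \cite{Gap,Wil}. It reduces to the cases of residually finite groups and of simple groups \cite{BM,Gap}; see \cite{EMST} for recent progress on the first case. These results rely on finite quotients, and by Zelmanov's theorem \cite{Z} a finitely generated group of finite exponent has only finitely many of them. Our problem therefore belongs to the second case.

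\begin{cor}
The Gap Conjecture holds for groups of finite exponent, even with $\sqrt t$ replaced by $t^\alpha$ for any $\alpha<1$.
\end{cor}

\begin{cor}
For all $m$ and $n$, every infinite quotient $G$ of $B(m,n)$ satisfies
$$\lim_{t\to\infty}\frac{\log\log\gamma_G^X(t)}{\log t}=1 .$$
This applies to every Tarski monster of prime exponent, and to $B(2,5)$ and $B(2,8)$ if they are infinite.
\end{cor}

Here is the plan of the proof. Small entropy produces a unitary representation with almost invariant subspaces of small dimension (Section 6). We cut these into almost irreducible blocks (Section 5). If the group has no finite quotients, then tensor powers of such a block cannot have many invariants, and this is incompatible with the law $g^n=1$ (Section 4). The last step rests on a concentration inequality for matrix coefficients, proved in Sections 2 and 3.

Several ideas are borrowed. The use of harmonic cocycles follows Kleiner \cite{Kl} and Ozawa \cite{Oz}, and the entropy inequality in Section 6 comes from \cite{EK,BDKY}. Section 3 uses the sampling method of Croot and Sisask \cite{CS}. The extraction of a finite group there is in the spirit of the theorems on approximate groups of bounded exponent \cite{Hr,BGT}. Section 4 is a linear analogue of Ab\'ert's argument that sufficiently transitive groups satisfy no law \cite{Ab}, and it composes two independent random operators as is done for permutations in \cite{MP}. Section 5 uses the canonical purification of a state \cite{DF} and a matrix form of stochastic localization \cite{El}.

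\section{Groups of finite exponent without finite quotients}

\emph{In Sections 2--5, $G$ is a group generated by a finite set $X$ that satisfies the law $g^n=1$ and has no non-trivial finite quotients.} Let $F$ be the free group on $X$ and $F_i$ its ball of radius $i$. A \emph{relator} is any word equal to $1$ in $G$. The letters $C,c$ denote positive constants, which may change from line to line and depend only on $G$, $X$ and the parameters declared fixed. We omit rounding to integers.

Representations are unitary unless stated otherwise. Given a representation $\sigma$ of $F$, put $M=\E\,\sigma(w_1)$, so that $0\le M\le1$. The \emph{energy} of a vector is
$$\En(v)=\E\|w_1v-v\|^2=2\langle(1-M)v,v\rangle .$$
Clearly $\|gv-v\|\le C|g|\En(v)^{1/2}$. By the spectral theorem, $\En(M^tv)$ is non-increasing in $t$, and
\begin{equation}\label{spec}
\E\|w_tv-v\|^2\le t\En(v),\qquad \En(M^tv)\le\|v\|^2/t,\qquad \sum_{t\ge0}\En(M^tv)\le2\|v\|^2 .
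\end{equation}
Since the sequence $\langle M^tv,v\rangle$ is log-convex, for a unit vector $v$ we have
\begin{equation}\label{logc}
\|M^tv\|^2\ge e^{-S}\quad\Longrightarrow\quad\En(M^tv)\le(S/t)\|M^tv\|^2 .
\end{equation}

The group acts on operators by conjugation. When $M$ and $\En$ are applied to an operator, they refer to this action and to the Hilbert--Schmidt norm $\|\cdot\|_2$. We write $\pr v$ for the operator $\xi\mapsto\langle\xi,v\rangle v$. A \emph{state} is a positive operator of finite rank and trace $1$. We use the following standard facts (see \cite{Bh,Wat}).

\begin{enumerate}
\item[(F1)] If $f=(f_i)\colon\mathbb R\to\ell^2$ is $\kappa$-Lipschitz and $a,b$ are self-adjoint, then $\sum_i\|f_i(a)-f_i(b)\|_2^2\le\kappa^2\|a-b\|_2^2$. Passing to self-adjoint dilations shows that $a\mapsto|a|$ is Lipschitz in $\|\cdot\|_2$, and so is $a\mapsto a\varphi(a^*a)$ whenever $s\varphi(s^2)$ is a Lipschitz function.
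\item[(F2)] For states, $\|\sqrt z-\sqrt{z'}\|_2^2\le\|z-z'\|_1\le2\|\sqrt z-\sqrt{z'}\|_2$.
\item[(F3)] The von Neumann entropy $H$ of a random state $z$ satisfies $H(\E z)-\E H(z)\ge\E\|\sqrt z-\sqrt{\E z}\|_2^2$. Relative entropy does not increase under measurements.
\item[(F4)] Let $P$ be a projection of finite rank. For $x\in X$, let $U(x)$ be a unitary factor in the polar decomposition of $P\sigma(x)P$. This defines a representation $U$ of $F$ on the range of $P$, and on this range $\|(\sigma(x)-U(x))v\|\le2\|(1-P)\sigma(x)v\|$ for $x\in X^{\pm1}$.
\end{enumerate}

The solution of the restricted Burnside problem \cite{Z} says that $F$ has only finitely many finite quotients of exponent dividing $n$. Each non-trivial one violates some relator of $G$. This gives the following.

\begin{lem}\label{zel}
There is $R_0$ such that any finite quotient of $F$ satisfying the law $g^n=1$ and all relators of length at most $R_0$ is trivial.
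\end{lem}

\begin{lem}\label{low}
There is $A>0$ with the following property. Let $U$ be a $d$-dimensional representation of $F$ and let $0<\delta\le(2d)^{-A}$. Suppose that $\|U(w)-1\|\le\delta|w|$ for all relators $w$ of length at most $1/\delta$. Then $\|U(x)-1\|\le C\delta$ for all $x\in X$.
\end{lem}

\begin{proof}
If $|g|\le\delta^{-1/2}$, the eigenvalues of $U(g)$ are within $C\delta|g|$ of $n$th roots of unity. Let $f(g)$ be the number of those near $1$. This integer differs by at most $Cd\sqrt\delta$ from
$$\varphi(g)=\frac1n\sum_{j=0}^{n-1}\tr U(g)^j .$$
We can write $\varphi(gh)=\langle a(g),b(h)\rangle$ with $a(g)=\bigoplus_{j<n}U(g)^{\otimes j}$. The dimension of the ambient space and the norms of $a(g)$ and $b(h)$ are at most $N=(2d)^{2n}$.

Put $p=CN^2$ and take any $g_1,\dots,g_p$ of length at most $\delta^{-1/2}/2$. By the pigeonhole principle, two of the $2^p$ subset sums of the vectors $a(g_i)$ are within $1/(4N)$ of each other. Hence there are $\epsilon_i\in\{0,\pm1\}$, not all zero, such that
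$$\Big|\sum_i\epsilon_if(g_ih)\Big|\le\tfrac14+Cpd\sqrt\delta<1\qquad(|h|\le\delta^{-1/2}/2).$$
These sums are integers, so they vanish. Thus the matrix $(f(gh))$, indexed by the ball of radius $\delta^{-1/2}/2$, has rank less than $p$.

Put $l=np^{2n}+R_0$. For some $i\le pl$, the submatrices indexed by $F_i$ and by $F_{i+l}$ have the same rank; all lengths involved are admissible if $A$ is large. Let $W$ be the span of the functions $f(g\,\cdot)$ on $F_{i+l}$, where $g\in F_i$. Then $W$ contains $f(g\,\cdot)$ for all $g\in F_{i+l}$, and restriction to $F_i$ is injective on $W$. For $u\in W$ and $x\in X^{\pm1}$, let $u\vartheta(x)$ be the element of $W$ that agrees with $u(x\,\cdot)$ on $F_i$. Then
$$f(g\,\cdot)\vartheta(w)=f(gw\,\cdot)$$
for $g\in F_i$ and all words $w$ of length at most $l$. If such a word is a relator, then the integers $f(gwh)$ and $f(gh)$ differ by less than $1$, so $\vartheta(w)=1$. In particular, $\vartheta$ is a linear (not necessarily unitary) representation of $F$.

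The span of the vectors $(\vartheta(g)^{\otimes n},1)$, $g\in F_k$, stabilizes at some $k\le p^{2n}$. The equation $\vartheta(g)^n=1$ is linear in this vector and holds on $F_k$, so it holds on all of $F$. By Burnside's theorem on linear groups of finite exponent, $\vartheta(F)$ is finite. By Lemma \ref{zel} it is trivial. Therefore $f(x)=f(1)=d$, which proves the lemma.
\end{proof}

A vector $v$ in a representation of $F$ is \emph{$R$-local} if, for $g\in F_R$, the vector $gv$ depends only on the image of $g$ in $G$. In a representation of $G$ this holds for all $v$ and $R$.

\begin{lem}\label{mix}
Let $v$ be $4m$-local and let $\xi=xv-v$, where $x\in X^{\pm1}$. Then for every vector $\zeta$,
$$\E|\langle w_m\xi,\zeta\rangle|^2\le Cm^{-c}\|\xi\|^2\|\zeta\|^2 .$$
\end{lem}

\begin{proof}
We may assume that $m$ is large and $\|\xi\|=1$. Put $\rho_k=M^k\pr\xi$ and $\theta=m^{-c}$ with $c$ small. At most $2/\theta$ eigenvalues of $\rho_{2m}$ exceed $\theta/2$, so its spectrum has a gap of length $\theta^2/8$ in $[\theta/2,\theta]$. Let $P$ be the spectral projection above this gap. By \eqref{spec} and (F1), $\En(P)\le C\theta^{-4}/m$.

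Relators of length less than $m$ fix the range of $P$ pointwise. Hence (F4) and Lemma \ref{low}, with $\delta=m^{-1/3}$, give $\|P(x-1)\|\le Cm^{-1/3}$. Since $\sum_{j<n}x^j\xi=0$, it follows that $\|P\xi\|\le Cm^{-1/3}$. Finally,
$$\|\rho_m\|^2\le\|\rho_m\|_2^2=\langle\rho_{2m}\xi,\xi\rangle\le\theta+\|P\xi\|^2\le2\theta .\qedhere$$
\end{proof}

\begin{thm}\label{slow}
There is $c>0$ such that the following holds for all large $R$ and all $t$. If $\|v\|,\|\zeta\|\le1$, $\En(v)\le1/R$, and $v$ is $(t+R)$-local, then
$$\PP\big(|\langle w_tv-M^tv,\zeta\rangle|>R^{-c}\big)\le\exp(-R^c).$$
\end{thm}

\begin{proof}
The martingale $\langle x_1\cdots x_iM^{t-i}v,\zeta\rangle$ has increments
$$\langle x_1\cdots x_{i-1}(x_i-M)M^{t-i}v,\zeta\rangle .$$
Group them into consecutive blocks of length $m=R^{1/4}$. The sum over a block is at most $CmR^{-1/2}=C/m$ in absolute value. By Lemma \ref{mix}, if $i$ is the $p$th index of its block, then the variance of the $i$th increment, conditioned on the preceding blocks, is at most $Cp^{-c}\En(M^{t-i}v)$. For fixed $p$, these energies add up to at most $1/R+2/m$, by \eqref{spec} and monotonicity. So the sum of the conditional variances of the blocks is at most $Cm^{-c}$. Freedman's inequality \cite{Fr} bounds the probability of a deviation $\theta\le1$ by $4\exp(-c\theta^2m^c)$.
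\end{proof}

\section{Almost central vectors}

In this section we replace the assumption of small energy in Theorem \ref{slow} by approximate invariance under conjugation. We write $a\ll b$ to mean that $b=a^\kappa$ for a sufficiently large constant $\kappa$. In a chain of such relations, the constants are chosen from left to right.

Given a representation of $G$ and a positive operator $z$ of finite rank, put
$$d_z(g)=\|(g-1)\sqrt z\|_2 .$$
This function of $g$ is symmetric and subadditive, and $d_z(g)^2$ is linear in $z$. A state $z$ is \emph{$(\theta,R)$-invariant} if $\|g\sqrt z-\sqrt zg\|_2\le\theta$ whenever $|g|\le R$. We also put $\overline M_m=\frac1m\sum_{i<m}M^i$.

\begin{lem}\label{fin}
Let $S$ be large and $S\ll S_1\ll R\ll m\ll j\ll R'$. Put $\theta=S^{-10}$, $i=R/100$, and $y_h=\overline M_m(h+h^{-1})/2$. Suppose that a state $z$ has the following properties:
\begin{enumerate}
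\item[(a)] $z$ is $(\theta,R')$-invariant;
\item[(b)] $\|(y_h-\operatorname{Re}\tr(zh))\sqrt z\|_2\le\theta$ for all $|h|\le R$;
\item[(c)] $\PP(d_z(w_{2j})\le1/10)\ge e^{-S}$;
\item[(d)] $\PP(d_z(w_{2i})\le1/S)\ge e^{-S_1}$.
\end{enumerate}
Then $d_z(x)\le1/S$ for all $x\in X$.
\end{lem}

\begin{proof}
Write $d=d_z$ and $\varphi(g)=\operatorname{Re}\tr(zg)=1-d(g)^2/2$. By (a), conjugation by an element of length at most $R'$ changes $d$ by at most $2\theta$.

\emph{Step 1. Suppose that $g_1,\dots,g_J$ have length at most $m^2$ and $d(g_p^{-1}g_q)\ge1$ for $p\ne q$. Then $J\le e^{2S}$.}

The function $\kappa=\exp(-10Sd^2)$ is positive definite, say $\kappa(g)=\langle g\xi,\xi\rangle$. By (c), $\|M^j\xi\|^2\ge e^{-1.1S}$. Let $a,b$ be independent copies of $w_j$. Then \eqref{logc} gives
$$\E\kappa(ag_pb)=\langle g_pM^j\xi,M^j\xi\rangle\ge\tfrac12e^{-1.1S}.$$
For given $a,b$, at most one $p$ satisfies $d(ag_pb)\le0.45$. Summing over $p$, we get $\frac12Je^{-1.1S}\le1+Je^{-2S}$, as required.

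\emph{Step 2. There is no $h$ with $|h|\le R$ and $1/S\le d(h)\le3/S$.}

Suppose there is one, and put $\delta=d(h)^2$. As $h^n=1$, we have $h-1=(h-1)^*T(h-1)$ with $\|T\|\le C$. Hence for $|a|,|b|\le R'$,
\begin{equation}\label{bd}
|\varphi(ahb)-\varphi(ab)|\le C\|(h-1)b\sqrt z\|_2\,\|(h-1)a^{-1}\sqrt z\|_2\le C\delta .
\end{equation}
The operator $y_h$ is the expectation of a symmetrically distributed random conjugate of $h^{\pm1}$. Let $g$ and $g'$ be independent products of $N=10/\delta$ independent such conjugates. By (b),
$$\E\varphi(g^{-1}g')=(1-\delta/2)^{2N}+O(N\theta)<0.1 .$$
By \eqref{bd}, changing one factor changes $\varphi(g^{-1}g')$ by at most $C\delta$. Azuma's inequality therefore gives $\PP(d(g^{-1}g')<1)\le e^{-c/\delta}$. Independent sampling now yields a family as in Step 1 with $J\ge e^{cS^2}$, a contradiction.

\emph{Step 3. A finite quotient.}

For $g,g'\in F_{R/4}$, write $g\sim g'$ if $d(g^{-1}g')\le1/S$. By Step 2, this is an equivalence relation, and it is preserved by left and right multiplication inside the ball. Each generator acts on the classes by a partial bijection through left multiplication. Extend these to permutations of the finite set of classes. In the resulting permutation representation of $F$, the basis vector $\xi$ given by the class of $1$ is $R/4$-local.

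Put $l=R^{1/4}$ and $v=M^l\xi/\|M^l\xi\|$. By (d) and \eqref{logc}, $\En(v)\le S_1/l$. Every $h\sim1$ of length at most $2i$ fixes $v$. So $w_{2i}v=v$ with probability at least $e^{-S_1}$, and Theorem \ref{slow} forces $\|M^iv\|^2\ge0.99$. Thus $\|v-M^iv\|\le0.1$, and by \eqref{spec} we have $\|gv-v\|<1$ for $|g|\le2l+1$. The supports of $v$ and $gv$ then meet, so $g$ is equivalent to an element of $F_{2l}$.

Consequently the classes of $F_{2l}$ form an $F$-invariant set, and all words $h\sim1$ of length at most $R/8$ act trivially on it. It follows that every element of $F$ acts on this set as some element of $F_{2l}$. The induced finite group satisfies the hypotheses of Lemma \ref{zel}, so it is trivial. Hence $x\sim1$ for all $x\in X$.
\end{proof}

Condition (b) is a form of ergodicity. We now remove it by passing to a random component of $z$.

\begin{lem}\label{loc}
There is $K$ such that the following holds for all large $B$. Consider a representation of $G$ and a positive operator $z_0$ of finite rank and trace at most $1$. Suppose that:
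\begin{enumerate}
\item[(i)] $\tr((1-P)z_0)\le B^{-K}$ for some projection $P$ of rank at most $e^B$;
\item[(ii)] $\|M^kz_0-z_0\|_1\le B^{-K}$ for all $k\le B^K$;
\item[(iii)] $\PP(d_{z_0}(w_{2k})\le\e)\ge\exp(-(B/\e)^7)$ for all $k\le B^K$ and $B^{-K}\le\e\le1$.
\end{enumerate}
Then $d_{z_0}(x)\le1/B$ for all $x\in X$.
\end{lem}

\begin{proof}
Suppose that $d_{z_0}(x)>1/B$. Then $\tr z_0\ge1/(4B^2)$. Normalize $z_0$ to be a state. This multiplies the errors in (i) and (ii) by at most $4B^2$, and (iii) remains true for $\e\ge B^{2-K}$ with $15$ in place of $7$. Choose
$$B\ll S\ll S_1\ll R\ll m\ll j\ll R'\ll j'\ll B^K .$$

Put $\lambda(z)=\tr((1-P)z)$ and $\Phi(z)=\|z\|_p^2$, where $p=1+1/B$. On states, $\Phi$ takes values in $[0,1]$ and is $2$-Lipschitz for the trace norm. The uniform convexity inequality of Ball, Carlen and Lieb \cite{BCL},
$$\|a+b\|_p^2+\|a-b\|_p^2\ge2\|a\|_p^2+2(p-1)\|b\|_p^2,$$
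implies that $\E\Phi(z)-\Phi(\E z)\ge B^{-1}\E\|z-\E z\|_p^2$ for any random state $z$. We also have $\|PaP\|_1\le e\|a\|_p$ and $\|z-PzP\|_1\le2\lambda(z)^{1/2}$. Therefore
\begin{equation}\label{uc}
(\E\|z-\E z\|_1)^2\le CB\big(\E\Phi(z)-\Phi(\E z)\big)+C\lambda(\E z).
\end{equation}

We define random states $z_1,\dots,z_{S_1+1}$, starting with $z_1=\overline M_mz_0$. Given $z_q=z$, choose $y=y_h$ with $|h|\le R$ so as to maximize
$$\big|\tr(\sqrt zy\sqrt zy)-\tr(zy)^2\big|,$$
and call this maximum $v(z)$. Select one of the two operators $\frac12\sqrt z(1\pm y)\sqrt z$ with probability equal to its trace, normalize it, and apply $\overline M_m$. The result is $z_{q+1}$. Its conditional expectation is $\overline M_mz$. Pairing with $(h+h^{-1})/2$ shows that
\begin{equation}\label{gain}
\E\big[\|z_{q+1}-\overline M_mz_q\|_1\;\big|\;z_q\big]\ge v(z_q).
\end{equation}
By (ii), $\|\E z_q-z_0\|_1\le4B^{2-K}$.

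Let $\nu$ be the law of $w_{2k}$ conditioned on $d_{z_0}\le\e$. For the values of $\e$ used below, the expectation of $\int d_{z_q}^2\,d\nu$ is at most $2\e^2$. By Markov's inequality, outside a set of states $z_q$ of probability $4\e^2/\e'^2$,
\begin{equation}\label{her}
\PP\big(d_{z_q}(w_{2k})\le\e'\big)\ge\tfrac12\exp(-(B/\e)^{15}).
\end{equation}

We claim that each $z=z_q$ is $(1/S_1,R')$-invariant with probability at least $1-1/S_1$. Since $z$ is a Ces\`aro average, $\|Mz-z\|_1\le2/m$. Apply \eqref{uc} to the random state $w_1zw_1^{-1}$. Together with (F2), this gives $\En(\sqrt z)\le m^{-1/4}$ unless $\lambda(Mz)>1/m$, and the latter event has probability less than $1/m$. Next take $k=j'$, $\e=S_1^{-3}$ and $\e'=S_1^{-2}/100$ in \eqref{her}. The lower bound there exceeds the exceptional probability in Theorem \ref{slow} for $v=\zeta=\sqrt z$. Also $\|g\sqrt zg^{-1}-\sqrt z\|_2\le2d_z(g)$. It follows that
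$$\|\sqrt z-M^{j'}\sqrt z\|_2^2\le1-\|M^{j'}\sqrt z\|_2^2\le S_1^{-2}/16 .$$
As $\En(M^{j'}\sqrt z)\le1/j'$, the claim follows.

In particular, $\E\|\overline M_mz_q-z_q\|_1\le C/S_1$. Now apply \eqref{uc} and \eqref{gain} conditionally on $z_q$, and sum over $q\le S_1$. The terms with $\Phi$ telescope up to a total error $C$. Hence $\E v(z_q)^2\le CB/S_1$ for some $q$.

For this $q$, the state $z=z_q$ satisfies all the hypotheses of Lemma \ref{fin} with probability $1-O(B^{-6})$. Indeed, (a) was just proved. When $z$ is $(1/S_1,R')$-invariant, the square of the norm in (b) is at most $v(z)+C/S_1$. Conditions (c) and (d) follow from \eqref{her} with $(\e,\e')$ equal to $(B^{-3},1/10)$ and $(S^{-2},S^{-1})$ respectively. So $\E d_z(x)^2=O(B^{-6})$, which contradicts $d_{z_0}(x)>1/B$.
\end{proof}

\begin{thm}\label{conc}
For every $a\in(0,1)$ there is $\eta>0$ such that the following holds for all large $t$. Let $\sigma,\sigma'$ be commuting representations of $G$, let $\KK$ be a subspace of dimension at most $t^{1/a}$, and let $\omega\in\KK$ have norm at most $1$. Suppose that for all $g\in G$,
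$$\|\sigma(g)\sigma'(g)\omega-\omega\|\le|g|t^{-a},\qquad\operatorname{dist}(\sigma(g)\omega,\KK)\le|g|t^{-a}.$$
Then for every $\zeta$ of norm at most $1$,
$$\PP\big(|\langle\sigma(w_t)\omega-M^t\omega,\zeta\rangle|>t^{-\eta}\big)\le\exp(-t^\eta).$$
\end{thm}

\begin{proof}
The symbols $M',\En'$ will refer to $\sigma'$. Put $s=t^{a/2}$. It suffices to prove an estimate of the required form for $w_s$. Indeed, it then applies to the last $s$ letters of $w_t$, and Theorem \ref{slow}, with $v=M^s\omega$, deals with the other letters. For $|g|\le2s$ we have
\begin{equation}\label{swap}
\sigma(g)\omega=\sigma'(g)^{-1}\omega+O(1/s).
\end{equation}

Choose $S\ll B\ll s$. After multiplying $\zeta$ by a power of $\sqrt{-1}$, it is enough to rule out an event $\Omega$ of probability at least $e^{-S}$ on which
\begin{equation}\label{bad}
\operatorname{Re}\langle\sigma(w_s)\omega-M^s\omega,\zeta\rangle\ge1/S .
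\end{equation}
Let $\QQ=\PP(\cdot\,|\,\Omega)$. Write $w_s=h_iu_i$, where $u_i$ is the sequence of the last $i$ letters, and put $a_i=\E_\QQ[\sigma(h_i)\,|\,u_i]$. The contractions $a_i$ commute with $\sigma'$, and $Y_i=a_i\sigma(u_i)\omega$ is a $\QQ$-martingale.

Put $\ell=\sqrt s$ and $\e_0=s^{-1/20}$. The increments of $Y$ are orthogonal, and the relative entropy of $\QQ$ with respect to $\PP$ is at most $S$. So there is an $i$ such that $\E_\QQ\|Y_{i+2\ell}-Y_i\|^2\le C\ell/s$ and the conditional relative entropy of the $2\ell$ letters preceding $u_i$ is at most $CS\ell/s$. By the inequalities of Markov and Pinsker, outside a set of $\QQ$-measure $\e_0$ the value of $u_i$ is \emph{good} in the following sense:
\begin{itemize}
\item $\E_\QQ[\|Y_{i+2\ell}-Y_i\|^2\,|\,u_i]\le\e_0^2$;
\item the conditional law of these $2\ell$ letters is within $\e_0^2$ of their $\PP$-law in total variation;
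\item $\PP(\Omega\,|\,u_i)\ge e^{-2S}$.
\end{itemize}

Fix a good value and put $v=a_i\omega$. If $l\le2\ell$ and $u_{i+l}=gu_i$, then \eqref{swap} gives
\begin{equation}\label{tr}
\|a_{i+l}\omega-\sigma'(g)v\|=\|Y_{i+l}-Y_i\|+O(1/s).
\end{equation}
Let $\mathcal V_l$ be the set of conditional expectations of $\sigma(w_{s-i-l})\omega$ on events of probability at least $e^{-3S}$. Then $a_{i+l}\omega\in\mathcal V_l$ outside conditional probability $e^{-S}$. Hence
\begin{equation}\label{near}
\E\operatorname{dist}(\sigma'(w_l)v,\mathcal V_l)^2\le C\e_0^2 .
\end{equation}
For $0<\e\le1$, the set $\mathcal V_l$ is covered by $\exp(CS/\e^2)$ balls of radius $\e$. To see this, take the mean of $N=8/\e^2$ independent copies of $\sigma(w_{s-i-l})\omega$. It lies within $\e/2$ of any given point of $\mathcal V_l$ with probability at least $\frac12e^{-3SN}$, and this bounds the size of an $\e$-separated subset.

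Let $k=w_l$ with $l$ uniform in $[0,\ell)$. Put $v_k=\sigma'(k)v$ and $z_0=\E\pr{v_k}$. We check the hypotheses of Lemma \ref{loc} for $\sigma'$. By \eqref{swap}, $v_k=b_k\omega+O(1/s)$, where $b_k=a_i\sigma(k)^{-1}$. This gives (i). Condition (ii) holds because $z_0$ is a Ces\`aro average of length $\ell$.

For (iii), note that for all $g$,
$$\|(\sigma'(g)-1)v_k\|^2=\big\langle b_k^*b_k\omega,\;|\sigma'(g)-1|^2\omega\big\rangle+O(1/s).$$
Fix $j\le B^K$ and $\e\in[B^{-K},1]$. By random sampling, choose $k_1,\dots,k_N$ with $N=C\e^{-4}$ so that the mean of the vectors $b_{k_p}^*b_{k_p}\omega$ is within $\e^2/10$ of $\E b_k^*b_k\omega$. By \eqref{near}, we may also require that the mean over $p$ of $\E\operatorname{dist}(\sigma'(w_j)v_{k_p},\mathcal V_{j+l_p})^2$ be at most $C\e_0^2$, where $l_p$ is the number of letters in $k_p$. With probability at least $1/2$, the tuple $(\sigma'(w_j)v_{k_p})_{p\le N}$ is then within $\e/4$, in root mean square, of one of $\exp(CS\e^{-6})$ fixed tuples. So two independent copies $g,g'$ of $w_j$ give tuples within $\e/2$ of each other with probability at least $\exp(-CS\e^{-6})$. In that case $d_{z_0}(g^{-1}g')\le\e$. This proves (iii).

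Lemma \ref{loc} gives $\E\En'(v_k)\le B^{-2}$. Averaging over $u_i$ and using \eqref{tr}, we find an index $I=i+l$ such that $\E_\QQ\En'(a_I\omega)\le2B^{-2}$. By \eqref{swap},
$$\|a_I(M^B-1)\sigma(u_I)\omega\|=\|(M'^B-1)a_I\omega\|+O(1/s).$$
Together with \eqref{spec}, this allows us to insert $M^B$ into the word:
$$\E_\QQ\langle\sigma(w_s)\omega,\zeta\rangle=\E_\QQ\langle\sigma(h_I)M^B\sigma(u_I)\omega,\zeta\rangle+O(B^{-1/2}).$$

Under $\PP$, the words $h_I$ and $u_I$ are independent. Apply Theorem \ref{slow} first to $h_I$ and the vector $M^B\sigma(u_I)\omega$, and then to $u_I^{-1}$ and the vector $M^{s-I+B}\zeta$. The exceptional set has $\QQ$-measure at most $2\exp(S-B^c)$. So the right-hand side equals $\langle M^{s+B}\omega,\zeta\rangle+O(B^{-c})$. Since $\|M^{s+B}-M^s\|\le B/s$, this contradicts \eqref{bad}.
\end{proof}

\section{A sufficient condition for the failure of the Burnside law}

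In this section and the next one we deal with sequences of objects and suppress the index. Constants do not depend on the index, and estimates are claimed only when it is large. The space $\mathbb M_r$ of complex $r\times r$ matrices carries the Hilbert--Schmidt inner product. We write $L_a$ for left multiplication by $a$.

\begin{defn}
Let $y\in\mathbb M_r$ be a sequence of random matrices with $\|y\|\le C$, and let $\rho_y=r^{-1}\E\pr y$, an operator on $\mathbb M_r$. We call $y$ \emph{spread} if for every $\delta>0$ there is $N$ such that the eigenvalues of $\rho_y$ exceeding $N/r^2$ have sum at most $\delta$.
\end{defn}

There are at most $Cr^2/N$ such eigenvalues. Hence $y$ is spread as soon as, for every $\delta$, the operator $\rho_y$ is $\delta$-close in $\|\cdot\|_1$ to an operator of norm $O_\delta(r^{-2})$, or $\sqrt{\rho_y}$ is $\delta$-close in $\|\cdot\|_2$ to an operator of norm $O_\delta(r^{-1})$. The property survives multiplication by bounded deterministic matrices, and also perturbations whose mean square norm is $o(r)$. The model example is a uniform random element of a finite irreducible matrix group, for which $\rho_y=r^{-2}$.

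\begin{defn}
A \emph{block} is a sequence of quadruples $(\pi,z,r,t)$, where $\pi$ is a representation of $G$, $z$ is a state of rank $r$, and
$$r\to\infty,\qquad r\le t,\qquad\|z\|\le C/r,\qquad\En(\sqrt z)\le C/t .$$
A block is \emph{almost irreducible} if for every fixed $\Lambda\ge2$ there are integers $j\in[t/(2\Lambda),t/\Lambda]$ such that $r\sqrt z\,\pi(w_j)\sqrt z$, viewed as a matrix on the range of $z$, is spread.
\end{defn}

\begin{thm}\label{noblock}
The group $G$ has no almost irreducible blocks.
\end{thm}

Suppose it has one, on a space $\HH$. Fix $\Lambda\ge2$ and $\delta_0>0$, and take $j$ as in the definition. Let $P$ be the projection onto the range of $z$, and put $J=\min(1,\sqrt{rz}/\delta_0)$. Then $\En(J)\le Cr/t$, and $y=J\pi(w_j)J$ is spread. Put $m=\sqrt t$ and $Y=y\,\pi(w_m)$, with $w_m$ independent of $y$.

Fix $k\ge1$ and consider the space of Hilbert--Schmidt operators from $(P\HH)^{\otimes k}$ to $\HH^{\otimes k}$. Call an operator $\rho=\sum_q\pr{A_q}$ on this space \emph{admissible} if
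$$\tr\rho\le1,\qquad\sum A_qA_q^*\le r^{-k},\qquad\sum A_q^*A_q\le r^{-k}.$$
These are conditions on the partial traces of $\rho$. They pass to smaller positive operators, and they are preserved by the map
$$\Theta(\rho)=\E\,L_{Y^{\otimes k}}\,\rho\,L_{Y^{\otimes k}}^* .$$

\begin{lem}\label{step}
There is $\eta>0$, depending only on $G$, $X$ and $k$, with the following property. For every $\delta>0$ there is $N$ such that $\tr(\Pi\,\Theta(\rho))\le\delta$ whenever $\rho$ is admissible and $\Pi$ is a projection with
$$\rk\Pi\le\min(t^\eta/\|\rho\|,\;r^{2k}/N).$$
\end{lem}

\begin{proof}
Let $\sigma_i(g)$ be conjugation by the operator of left multiplication by $\pi(g)$ in the $i$th tensor factor. Put $\rho'=\E\,\sigma_1(w_m)\cdots\sigma_k(w_m)\rho$. This operator is admissible, and $\|\rho'\|\le\|\rho\|$. Define a positive operator $T$ on $\mathbb M_r^{\otimes k}$ by
$$r^{-k}\langle Tb,b\rangle=Q(b)=\tr(\Pi L_b\rho'L_b^*).$$
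The two conditions on partial traces give $T\le1$ and $\tr T\le\rk\Pi$, respectively. We must bound $\tr(\Pi\,\Theta(\rho))=\E Q(y^{\otimes k})$.

Fix a small $\theta\in(0,\delta)$, and let $y_1,\dots,y_k$ be independent copies of $y$. Since $y$ is spread, for large $N$ we have
$$\E Q(y_1\otimes\dots\otimes y_k)=\tr(T\rho_y^{\otimes k})\le\theta .$$
This settles the case $k=1$, so let $k\ge2$.

Put $\mathbf J=L_{J^{\otimes k}}$, and define
$$\omega=\|\rho\|^{-1/2}\mathbf J\rho'\mathbf J,\qquad\zeta=(\rk\Pi)^{-1/2}\mathbf J\Pi\mathbf J .$$
Both have Hilbert--Schmidt norm at most $1$. If $y_i=J\pi(g_i)J$, then
$$Q(y_1\otimes\dots\otimes y_k)=(\|\rho\|\rk\Pi)^{1/2}\langle\sigma_1(g_1)\cdots\sigma_k(g_k)\omega,\zeta\rangle .$$
Admissibility gives $\|L_b\rho'\|_2^2\le\|\rho\|r^{-k}\|b\|_2^2$. So moving a group element $g$ past $\mathbf J$ changes $\omega$ by at most $C|g|t^{-1/2}$. It follows that $\sigma_i(g)\omega$ is within this distance of the space $\KK$ of operators on $\mathbb M_r^{\otimes k}$, which contains $\omega$ and has dimension $r^{4k}$. By \eqref{spec}, it also follows that $\sigma_1(g)\cdots\sigma_k(g)$ moves $\omega$ by at most $C|g|t^{-1/4}$.

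Hence Theorem \ref{conc} applies at time $j$, with $a=1/(5k)$, $\sigma=\sigma_i$ and $\sigma'=\prod_{l\ne i}\sigma_l$. Let $\eta$ be the exponent it provides. Replacing the operators $\sigma_i(g_i)$ by their expectations one at a time, and using $\|\rho\|\rk\Pi\le t^\eta$, we obtain
\begin{equation}\label{tail}
\PP\big(Q(y_1\otimes\dots\otimes y_k)>2\theta\big)\le k\exp(-j^\eta).
\end{equation}

Suppose now that $\E Q(y^{\otimes k})>\delta$. Complete $y/\sqrt r$ to a unit vector $\psi(y)\in\mathbb M_r\oplus\mathbb C$, extend $T$ by zero, and put $\tau_q=\E\pr{\psi(y)}^{\otimes q}$. The relative entropy of $\tau_{kq}$ with respect to $\tau_q^{\otimes k}$ equals $kH(\tau_q)-H(\tau_{kq})$.

Arrange the tensor factors in $k$ rows of length $q$, and apply the measurement $\{T,1-T\}$ to each column. Consider the event that at least $\delta q/2$ columns give the outcome $T$. In the state $\tau_{kq}$, its probability is at least $\delta/2$. In the state $\tau_q^{\otimes k}$, the rows carry independent matrices $y_1,\dots,y_k$, and the columns are independent given these matrices. So by \eqref{tail}, for $q\le t^{\eta/2}$ the probability is at most $2^{q+1}(2\theta)^{\delta q/2}$. By (F3),
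$$\frac{H(\tau_q)}q-\frac{H(\tau_{kq})}{kq}\ge\frac1k\Big(\frac{\delta^2}4\log\frac1{2\theta}-3\Big)\qquad(q\le t^{\eta/2}).$$
Sum these inequalities over $q=1,k,k^2,\dots$. There are at least $\eta\log t/(2\log k)$ terms, while the left-hand sides add up to at most $H(\tau_1)\le3\log t$. This is impossible if $\theta$ is small enough in terms of $\delta$, $\eta$ and $k$.
\end{proof}

\begin{cor}\label{powers}
There is $p$, depending only on $G$ and $X$, with the following property. If $Y_1,\dots,Y_p$ are independent copies of $Y$ and $Z=Y_p\cdots Y_1P\in\mathbb M_r$, then $Z^{\otimes k}$ is spread for every $k\le n$.
\end{cor}

\begin{proof}
Take $p\ge2k/\eta$ for all $k\le n$. Given $\delta$, take $N$ from Lemma \ref{step}, and put $\lambda_i=\max(t^{-i\eta},N/r^{2k})$. Let $\rho_0=r^{-k}\pr{P^{\otimes k}}$. Obtain $\rho_{i+1}$ from $\Theta(\rho_i)$ by deleting the eigenvalues above $\lambda_{i+1}$. There are at most $1/\lambda_{i+1}$ of them, so by the lemma their sum is at most $\delta$. Thus $\rho_{Z^{\otimes k}}=\Theta^p(\rho_0)$ is within $p\delta$ of $\rho_p$ in trace norm, and $\|\rho_p\|\le N/r^{2k}$.
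\end{proof}

\begin{lem}\label{word}
Let $Z,Z'\in\mathbb M_r$ be independent random contractions whose tensor powers of order at most $n$ are spread. If $r\to\infty$ and $z\in\mathbb M_r$ satisfies $\|z\|\le C/r$, then $\E|\tr(z(ZZ')^n)|^2\to0$.
\end{lem}

\begin{proof}
Let $T_k$ map $b\in\mathbb M_r^{\otimes k}$ to the random variable $\tr(bZ^{\otimes k})$, regarded as an element of $L^2$ of the law of $Z$. Define $T'_k$ similarly. Call a projection $\Pi$ on $L^2$ \emph{$k$-bounded} if $\|\Pi T_k\|^2=O(r^{-k})$, and use the same term for $T'_k$. By assumption, for every $\delta>0$ there is a $k$-bounded $\Pi$ with $\|(1-\Pi)T_k\|_2^2\le\delta r^k$.

Let $W$ be an alternating product containing $k\le n$ factors $Z$ and $l\le n$ factors $Z'$. Regard it as an element of $L^2\otimes L^2\otimes\mathbb M_r$. We claim that for every $\delta>0$ there are a $k$-bounded projection $\Pi$ on the first factor and an $l$-bounded projection $\Pi'$ on the second such that
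$$\|(1-\Pi)W\|\le\delta\sqrt r,\qquad\|(1-\Pi')W\|\le\delta\sqrt r .$$

This is trivial for the empty product. Let $W=ZW_0$; the other case is symmetric. Take $\Pi'$ from the inductive hypothesis for $W_0$ and $\delta/2$. It commutes with multiplication by the contraction $Z$, so $\|(1-\Pi')W\|\le\delta\sqrt r/2$.

The formula for a matrix product reads $W=(T_k\otimes T'_l\otimes1)\Xi$, where $\Xi$ is a tensor product of $k+l+1$ copies of $\sum_ie_i\otimes e_i$. As the product alternates, no copy joins two indices belonging to factors $Z$. So the partial trace of $\pr\Xi$ onto $\mathbb M_r^{\otimes k}$ is the scalar $r^{l+1-k}$. Therefore
$$\|(1-\Pi)\Pi'W\|^2\le\|\Pi'T'_l\|^2\,\|(1-\Pi)T_k\|_2^2\;r^{l+1-k}.$$
A suitable $k$-bounded $\Pi$ makes this at most $\delta^2r/4$, and the claim follows.

Now take $W=(ZZ')^n$. Then $\tr(zW)=(T_n\otimes T'_n)\Xi_z$ for a tensor $\Xi_z$ with $\|\Xi_z\|^2=r^{2n-1}\|z\|_2^2\le Cr^{2n-2}$. So $\Pi\Pi'\tr(zW)$ has $L^2$-norm $O_\delta(1/r)$. It differs from $\tr(zW)$ by at most $2\delta\sqrt r\|z\|_2\le C\delta$.
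\end{proof}

\begin{proof}[Proof of Theorem \ref{noblock}]
Take $Z$ from Corollary \ref{powers} and an independent copy $Z'$. Deleting the factors $J$ and $P$ turns them into $\pi(g)$ and $\pi(g')$ for some random $g,g'\in G$. We have $P\sqrt z=\sqrt z$ and $\|J\sqrt z-\sqrt z\|_2\le\delta_0$. By \eqref{spec}, $\E\|[\pi(w_i),\sqrt z]\|_2\le C\Lambda^{-1/2}$ for $i\le t/\Lambda$. Moving $\sqrt z$ to the left one factor at a time gives
$$\E\big\|(ZZ')^n\sqrt z-\sqrt z\,\pi((gg')^n)\big\|_2\le Cnp(\delta_0+\Lambda^{-1/2}).$$
Here neither $C$ nor $p$ depends on $\delta_0$ and $\Lambda$, so we can make the right-hand side less than $1/2$. Since $(gg')^n=1$, we get $\E|\tr(z(ZZ')^n)|\ge1/2$. This contradicts Lemma \ref{word}.
\end{proof}

\section{Constructing almost irreducible blocks}

A reducible representation can be split by measuring operators that commute with it. The next lemma is an approximate version of this. It will reduce the rank by a factor of about $\ell$ while increasing the energy by a factor $\tau$ that is only slightly larger.

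\begin{lem}\label{meas}
Let $U$ be a finite-dimensional representation of $F$ and $P$ a projection of rank $r$. Let $N_a=PN_aP$ be finitely many self-adjoint operators such that
$$\sum N_a^2\le\tfrac12,\qquad\sum\En(N_a)\le\lambda r,\qquad\sum|\tr(N_ab)|^2\le\e^2r\|b\|_2^2\quad\text{for all }b .$$
Put $y=\sum_{a,a'}N_aN_{a'}^2N_a$. Then $\En(y)\le C\lambda r$. Moreover, for any $\tau\ge\ell\ge1$ there is a random operator $K$, with $K-1=P(K-1)P$, such that $\rho=KK^*$ satisfies
$$\E\rho=1,\qquad\E\,\En(K)\le C\tau\lambda r,$$
$$\E\tr\big(y\rho1_{[0,\ell]}(\rho)\big)\le4r\sqrt{\ell/\tau},\qquad\E|\tr(P\rho)-r|^2\le Ce^{C\tau}\e^2r^2 .$$
\end{lem}

\begin{proof}
Let $V_i$ run over the products $N_aN_{a'}$, and put $\Psi(b)=\sum V_ibV_i^*$. The family $(V_i)$ is closed under adjoints, and $\Psi(1)=y\le1/2$. As an operator on the Hilbert--Schmidt space, $\Psi$ is the square of a self-adjoint contraction, so it is positive semidefinite. The Leibniz rule gives $\sum\En(V_i)\le C\lambda r$ and $\En(y)\le C\lambda r$.

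Let $\beta_i$ be independent standard complex Brownian motions, and put $Z=\sum\beta_iV_i$. Solve
$$dK=dZ\,K-\tfrac12yK\,ds,\qquad K_0=1 .$$
By It\^o's formula, $\E KK^*=1$ and $d(K^*K)=K^*(dZ+dZ^*)K$.

Let a prime denote conjugation by a given generator. Then $\E K_sK_s'^*=e^{s\mathcal L}(1)$, where
$$\mathcal L(b)=\sum V_ibV_i'^*-\tfrac12yb-\tfrac12by'.$$
The map $\mathcal L$ is self-adjoint, so $e^{s\mathcal L}\ge1+s\mathcal L$. This gives $\E\|K_s-K_s'\|_2^2\le s\sum\|V_i-V_i'\|_2^2$, which proves the energy estimate for all $s\le\tau$.

The drift of $\tr(P\rho^2)$ is $2\tr(\Psi(\rho)\rho)\le2\tr(P\rho^2)$, so $\E\tr(P\rho^2)\le e^{2s}r$. The quadratic variation of the martingale $\tr(P\rho)$ grows at the rate $2\sum|\tr(V_i\rho)|^2\le\e^2r\tr(P\rho^2)$. This proves the last estimate for all $s\le\tau$.

Finally, put $h=\ell\rho(\rho+\ell)^{-2}$, so that $h\le\rho(\rho+\ell)^{-1}$. The drift of $\ell^2\tr(K^*K+\ell)^{-1}$ equals
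$$2\ell\tr\big(\Psi(\rho(\rho+\ell)^{-1})\,h\big)\ge2\ell\tr(\Psi(h)h)\ge2\ell\tr(yh)^2/r .$$
The last step is the Cauchy--Schwarz inequality for $\Psi$, applied to $h$ and $1$. The quantity $\ell^2\tr(K^*K+\ell)^{-1}$ can exceed its initial value by at most $r$. Hence $\E\tr(yh)\le r/\sqrt{\ell\tau}$ at some deterministic time $s\le\tau$. Take $K=K_s$ and note that $\rho1_{[0,\ell]}(\rho)\le4\ell h$.
\end{proof}

\begin{thm}\label{block}
Let $\kappa\in(0,1)$. Suppose that there is a sequence of representations $\pi$ of $G$, states $z_0$, and numbers $T\to\infty$ such that
$$\rk z_0\le T^{1-\kappa},\qquad\En(\sqrt{z_0})\le1/T,\qquad\sum_{x\in X}d_{z_0}(x)^2\ge c .$$
Then $G$ has an almost irreducible block.
\end{thm}

\begin{proof}
Let $U$ be the representation of $F$ on the range $\HH_0$ of $z_0$ given by (F4). In this proof all states are supported on $\HH_0$, and $\En$ refers to $U$ unless stated otherwise. Put $T_0=T^{1-\kappa/2}$, and consider the following linear functions of a state $z$:
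$$e_j(z)=\E\|(\pi(w_j)-U(w_j))\sqrt z\|_2^2,\qquad e(z)=\sum_{1\le j\le T_0}e_j(z)/j .$$
The operator $\sqrt{z_0}$ has energy $O(1/T)$ for each of the actions $b\mapsto\pi(g)b\pi(g)^{-1}$, $b\mapsto U(g)b\pi(g)^{-1}$ and $b\mapsto U(g)bU(g)^{-1}$. By \eqref{spec}, $e_j(z_0)\le Cj/T$, and so $e(z_0)\to0$.

Put $\rho(z,j)=\E\pr{U(w_j)\sqrt z}$ and $H(z,j)=H(\rho(z,j))\le2\log T_0$. This entropy is non-decreasing in $j$. It is concave in $z$, because $\rho(z,j)$ has the same non-zero spectrum as a Gram matrix that depends linearly on $z$.

\emph{Step 1. A variational problem.} Choose $\gamma\in(0,1)$ and $c_0>0$ such that $\rk z_0\le T_0^{\gamma-2c_0}$. Consider triples $(z,r,t)$ with
$$\rk z\le r\le T_0,\qquad\tfrac14\le t\le T_0,\qquad\En(\sqrt z)\le1/t .$$
For positive constants $\lambda,\delta$ to be fixed shortly, put
$$u=\frac{\log r-\gamma\log t}{\log T_0},\qquad\Phi(z,r,t)=e^{\lambda u}\log T_0+\delta H(z,\lfloor t\rfloor).$$
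Note that $|u|\le2$. A \emph{decomposition} of $z$ is a random triple $(z',r',t')$ with $\E z'=z$. Let $V(z)$ be the infimum of $\E\Phi$ over all decompositions of $z$. By Carath\'eodory's theorem, finitely supported decompositions suffice. Clearly $V$ is convex and $V(z)\le\Phi(z,r,t)$.

Let $(z,r,t)$ be a triple. Suppose that $z=\E z'$, that $\E\,\En(\sqrt{z'})=O(1/t)$, and that $\rk z'\le r'\le r$ with $r/r'$ bounded. Put $t'=\min(t,1/\En(\sqrt{z'}))$. The entropy term of $\Phi$ does not increase on average, and expanding the exponential gives
\begin{equation}\label{var}
\E\Phi(z',r',t')-\Phi(z,r,t)\le\lambda e^{\lambda u}\Big(\E\log\frac{r'}r+\gamma\,\E\log\big(1+t\En(\sqrt{z'})\big)+o(1)\Big).
\end{equation}

\emph{Step 2. Choice of the block.} Take a decomposition of $z_0$ with $\E\Phi\le V(z_0)+1$. Choose a smooth function $\chi\ge0$, supported in $[-1,1]$, with $\sum_{i\in\mathbb Z}\chi(s-i)^2=1$, and put $f_i(s)=s\chi(\log_2s-i)$. Split each state of the decomposition further as $z=\sum f_i(\sqrt z)^2$. By (F1), $\sum\En(f_i(\sqrt z))\le C/t$. Also $\sum\rk f_i(\sqrt z)\cdot\|f_i(\sqrt z)\|^2\le C$. Apply \eqref{var} with $r'=r$, and then lower $r'$ to the true rank. We obtain a decomposition of $z_0$ in which
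$$r=\rk z,\qquad\E\,r\|z\|\le C,\qquad\E\Phi\le V(z_0)+C .$$

Since $V(z_0)\le(e^{-2\lambda c_0}+2\delta)\log T_0$, the probability that $u>-c_0$ is at most $e^{-\lambda c_0}+2\delta e^{\lambda c_0}+o(1)$. This is as small as we wish if we fix first $\lambda$ large and then $\delta$ small. On the other hand, $\sum d_z(x)^2\ge c/2$ with probability bounded away from zero. By convexity, $\E(\Phi-V(z))\le C$. Markov's inequality now provides a triple such that
\begin{gather}
u\le-c_0,\qquad\sum_xd_z(x)^2\ge c/2,\qquad\|z\|\le C/r,\qquad e_1(z)\le C/T,\qquad e(z)\to0,\notag\\
\Phi(z,r,t)\le V(z)+C.\label{min}
\end{gather}
In particular $r\le t$ and $t\to\infty$, and $\sqrt z$ has energy $O(1/t)$ for $\pi$ as well.

To see that $r\to\infty$, note that for some $x\in X$ the range of $\pi(x)-1$ contains a unit vector $\xi$ with $\langle z\xi,\xi\rangle\ge c/r$. For each fixed $m$ we then have $\E\langle z\pi(w_m)\xi,\pi(w_m)\xi\rangle\ge c/r-o(1)$. By Lemma \ref{mix}, the left-hand side is at most $Cm^{-c}$. So $r\to\infty$, and $(\pi,z,r,t)$ is a block.

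\emph{Step 3. Almost commuting operators.} Fix $\Lambda\ge2$. Comparing our triple with $(z,r,t/(2\Lambda))$ in \eqref{min}, we see that $H(z,j)$ increases by at most $C$ between the times $t/(2\Lambda)$ and $t$. So there is $j\in[t/(2\Lambda),t/\Lambda]$ with
$$H(z,j+1)-H(z,j)\le C/t,\qquad e_j(z)\to0 .$$
Put $A=\sqrt{rz}$. It suffices to prove that $AU(w_j)A$ is spread. Its covariance operator is $\tilde\rho=L_A\rho(z,j)L_A$.

Identify the space of operators on $\HH_0$ with $\HH_0\otimes\overline{\HH}_0$, and let $F$ act through $U$ on the first factor. By (F3), $\sqrt{\rho(z,j)}$ has energy at most $C/t$. Both partial traces of $\rho(z,j)$ are at most $C/r$, and $\En(A)\le r/t$. Hence by (F1), the operator $\sqrt{\tilde\rho}=|\sqrt{\rho(z,j)}L_A|$ also has energy at most $C/t$.

Take a Schmidt decomposition
$$\sqrt{\tilde\rho}=\sum_as_a\,B_a\otimes B_a',\qquad s_a>0,$$
where $(B_a)$ and $(B'_a)$ are orthonormal families of self-adjoint operators. Computing partial traces and the energy, we find
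$$\sum s_a^2B_a^2\le Cz,\qquad\sum s_a^2B_a'^2\le C/r,\qquad\sum s_a^2\En(B_a)\le C/t .$$
The terms with $s_a\ge\e$ therefore add up to an operator of norm at most $C\e^{-3}/r$. So we are done unless, along a subsequence and for some $\e\to0$, we have $\sum_{s_a<\e}s_a^2\ge c$.

Assume this. For a small constant $c_1$, the operators $N_a=c_1\sqrt r\,s_aB_a$ with $s_a<\e$ satisfy the hypotheses of Lemma \ref{meas}, where $P$ is the support of $z$ and $\sum\En(N_a)\le Cr/t$. The operator $y$ of that lemma satisfies $y\le Crz$ and $\tr y=\|\sum N_a^2\|_2^2\ge cr$. Consequently
$$\mu:=\tr(zy^2)\ge cr^{-1}\tr y^3\ge c .$$

\emph{Step 4. A better decomposition.} Fix a large $\ell$, put $\tau=\ell^{1/\sqrt\gamma}$, and take $K$ from Lemma \ref{meas}. The constants below do not depend on $\ell$. Choose smooth functions $\varphi_1,\varphi_2$ with $\varphi_1^2+\varphi_2^2=1$, such that $\varphi_1=0$ on $[0,1/2]$ and $\varphi_2=0$ on $[1,\infty)$. Put
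$$W_0=\sqrt z\,(1-y^2)^{1/2},\qquad W_i=\sqrt z\,yK\varphi_i(K^*K/\ell)\quad(i=1,2).$$
Then
$$z=W_0W_0^*+\E W_1W_1^*+\E W_2W_2^* .$$
Normalizing the operators $W_iW_i^*$ and weighting them by their traces, we obtain a random state $z'$ with $\E z'=z$.

By (F1) and Lemma \ref{meas}, $\En(|W_0^*|)\le C/t$ and $\E\,\En(|W_i^*|)\le C\tau/t$. The parts with $i=1,2$ have total weight $\mu$. So Jensen's inequality gives
$$\E\log\big(1+t\En(\sqrt{z'})\big)\le\mu\log\tau+C .$$
The part with $i=2$ has weight at most $C\sqrt{\ell/\tau}$. Further, $\rk W_1\le2\tr(PKK^*)/\ell$ and $\|W_1\|_2^2\le C\tr(PKK^*)/r$, while $\tr(PKK^*)/r\to1$ in $L^2$. So we can take $r'=4r/\ell$ on a set of weight $\mu-C\sqrt{\ell/\tau}-o(1)$, and $r'=r$ elsewhere.

The expression in parentheses in \eqref{var} is now at most
$$-\mu(1-\sqrt\gamma)\log\ell+C+o(1).$$
For large $\ell$, this contradicts \eqref{min}.
\end{proof}

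{\bf Remark.} Step 4 trades rank for energy at a rate arbitrarily close to one to one, and this is why we need $\gamma<1$. Entropy $o(t)$ would only give states with $\rk z_0=o(T)$. By contrast, the arguments of Sections 2--4 work under any polynomial bound on the rank.

\section{Almost invariant states in groups of small entropy}

\begin{lem}\label{start}
Let $\Gamma$ be an infinite finitely generated group of exponent $n$, and let $G=\langle X\rangle$ be a subgroup of finite index, with $X$ finite. Suppose that for some $\alpha<1$ the entropy of the random walk on $\Gamma$ is at most $t^\alpha$ for infinitely many $t$. Then $G$ admits a sequence $(\pi,z_0,T)$ as in Theorem \ref{block}.
\end{lem}

\begin{proof}
Let $\mu$ be a convolution power of the step distribution on $\Gamma$ whose support contains $X^{\pm1}$. Denote its convolution powers by $\mu^t$ and their entropies by $H_t$. The increments of $H_t$ are non-negative and non-increasing \cite{KV}. So
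$$H_{t+1}-H_t\le Ct^{\alpha-1}$$
for infinitely many $t$, and we consider only these $t$. In particular the asymptotic entropy vanishes, and $\Gamma$ is amenable \cite{KV}.

By a theorem of Mok, Korevaar--Schoen and Shalom (see \cite{Oz}), an infinite finitely generated amenable group has a non-zero $\mu$-harmonic cocycle. This is a map $b$ into the space of a unitary representation $\pi$ such that
$$b(gh)=b(g)+\pi(g)b(h),\qquad\sum_g\mu(g)b(g)=0 .$$
Put $\varrho_k=\sum_g\mu^k(g)\pr{b(g)}$. Then $\varrho_k=\sum_{i<k}M_\mu^i\varrho_1$, where $M_\mu$ averages conjugation by $\pi$ over $\mu$. Hence $\tr\varrho_k=k\tr\varrho_1$, so $b$ is unbounded and cannot vanish on $G$. We may assume that $\|b(x_0)\|=1$ for some $x_0\in X$. Put $\varrho=\varrho_{t+1}$.

The difference $H_{t+1}-H_t$ is the $\mu$-average of the relative entropies of the measures $g\mu^t$ with respect to $\mu^{t+1}$. Hence $\|\sqrt{x_0\mu^t}-\sqrt{\mu^{t+1}}\|^2\le Ct^{\alpha-1}$. For any vector $\xi$, the function $\langle b(\cdot),\xi\rangle$ has mean $\langle b(x_0),\xi\rangle$ under $x_0\mu^t$ and mean $0$ under $\mu^{t+1}$. As $x_0\mu^t\le C\mu^{t+1}$, the Cauchy--Schwarz inequality gives
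\begin{equation}\label{cr}
|\langle b(x_0),\xi\rangle|^2\le Ct^{\alpha-1}\langle\varrho\xi,\xi\rangle .
\end{equation}

For $x\in X$, let $p_x=1-\frac1n\sum_{i<n}\pi(x)^i$ be the projection onto the range of $\pi(x)-1$. Since $b(x^n)=0$, we have $p_xb(x)=b(x)$. Put
$$P_\theta=1_{(\theta,\infty)}(\varrho),\qquad D(\theta)=\sum_{x\in X}\tr(P_\theta p_x).$$
Taking $\xi=(1-P_\theta)b(x_0)$ in \eqref{cr}, we get $\|\xi\|^2\le C\theta t^{\alpha-1}$. Thus $1/2\le D(\theta)\le Ct$ for $1\le\theta\le t^{(1-\alpha)/2}$. By the pigeonhole principle, there is $\theta\ge t^{(1-\alpha)/4}$ such that
$$\tfrac12\le D:=D(\theta)\le CD(2\theta).$$

Put $P=P_\theta$, $f(s)=\min((s-\theta)_+,\theta)$ and $A=f(\varrho)/\theta$. We have $|f(s)-f(s')|^2\le(s-s')(f(s)-f(s'))$ and $(1-M_\mu)\varrho\le\varrho_1$. Therefore
$$\sum_g\mu(g)\|[\pi(g),f(\varrho)]\|_2^2\le2\tr\big(f(\varrho)(1-M_\mu)\varrho\big)\le C\theta .$$
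Write $\approx$ for equality up to $O(\theta^{-1/2})$ in the Hilbert--Schmidt norm. Then $\pi(x)A\approx A\pi(x)$ and $p_xA\approx Ap_x$.

It remains to discard the part of $A$ on which $G$ acts almost trivially. Let $a_x=Pp_xP$, and let $E$ be the projection onto the span of the ranges of the projections $1_{[1/2,1]}(a_x)$, $x\in X$. Then $\rk E\le2D$. We have $(1-P)p_xA\approx0$, and
$$\|(P-E)p_xA\|_2\le2\|(a_x-a_x^2)A\|_2=2\|Pp_x(1-P)p_xA\|_2 .$$
So $(1-E)p_xA\approx0$. Since $\pi(x)^{\pm1}-1=p_x(\pi(x)^{\pm1}-1)$, it follows that $(1-E)(\pi(x)^{\pm1}-1)A\approx0$. Hence $A[\pi(x),E]A\approx0$.

The positive contraction $A'=AEA$ therefore satisfies $\pi(x)A'\approx A'\pi(x)$ and $p_xA'\approx p_xA^2$. As $\sum_x\|p_xA^2\|_2^2\ge D(2\theta)$, we get
$$\sum_x\|p_xA'\|_2^2\ge cD,\qquad cD\le\|A'\|_2^2\le\rk A'\le2D .$$
So the state $z_0=A'^2/\|A'\|_2^2$ satisfies $\sum_xd_{z_0}(x)^2\ge c$ and $\En(\sqrt{z_0})\le1/T$, where $T=c\theta D$. Finally, $D\le Ct$ and $\theta\ge t^{(1-\alpha)/4}$ imply that $T\to\infty$ and that $\rk z_0\le T^{1-\kappa}$ for some fixed $\kappa>0$.
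\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that a group $\Gamma$ violates the entropy bound for some $\alpha<1$ and infinitely many $t$. By the solution of the restricted Burnside problem, the intersection $G$ of all subgroups of finite index in $\Gamma$ has finite index. So $G$ is finitely generated and has no non-trivial finite quotients. By Lemma \ref{start} and Theorem \ref{block}, $G$ has an almost irreducible block. This contradicts Theorem \ref{noblock}.
\end{proof}

\end{document}
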